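\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title{Finite symmetry groups of definite $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $G$ act smoothly, effectively and orientation preservingly on a closed definite $4$-manifold $X$ with $H_1(X;\Z)=0$. We prove that $G$ has a subgroup of index at most two which embeds in $SO(5)$, embeds in the isometry group of $\CP^2$, or is one of $PSL_2(13)$ and $A_7$. No assumption is made on the action on homology. We also show that $PSL_2(13)$ does occur, although it is not the group of any equivariant connected sum of linear actions. Among groups with no subgroup of index two, this decides exactly which ones act, with the single exception of $A_7$.
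\end{abstract}

\maketitle

\section{Introduction}

By a \emph{definite $4$-manifold} we will mean a closed, connected, smooth, oriented $4$-manifold $X$ with $H_1(X;\Z)=0$ whose intersection form is positive definite, possibly of rank zero. All actions on $4$-manifolds are smooth, effective and orientation preserving.

The standard examples are equivariant connected sums of linear actions on $S^4$ and $\CP^2$, with the summands joined along a tree. Call a finite group \emph{linear} if it is isomorphic to a subgroup of $SO(5)$ or of $PU(3)\rtimes\Z_2$, the isometry group of $\CP^2$. A finite group acting on a tree preserves a vertex or an edge, so the groups of the standard examples are exactly the linear groups.

Hambleton and Lee \cite{hl95} asked which finite groups act on connected sums of copies of $\CP^2$, and how closely such an action resembles a standard example. For cyclic groups of odd order the resemblance is very close \cite{hl95,ht}, and for groups of odd prime order Baraglia \cite{bar1} showed that it extends to the weights of all equivariant line bundles. Here we take up the first question for arbitrary finite groups.

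{\bf Problem:} Determine the finite groups that act on some definite $4$-manifold.

Our main result says that, up to index two, there are at most two non-linear groups.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group acting on a definite $4$-manifold. Then $G$ has a subgroup of index at most two which is linear or is isomorphic to $PSL_2(13)$ or $A_7$.
\end{theorem}

One might expect the exceptions to be artefacts of the proof, and every action to resemble a standard example. This is false.

\begin{theorem}\label{thm:ex}
\begin{itemize}
\item[(1)] The non-linear group $PSL_2(13)$ acts on a definite $4$-manifold.
\item[(2)] There is an action of $A_5$ on a definite $4$-manifold whose action on the intersection lattice is not that of any standard example.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:iff}
Let $G\not\cong A_7$ be a finite group with no subgroup of index two. Then $G$ acts on a definite $4$-manifold if and only if $G$ embeds in $SO(5)$, embeds in $PU(3)$, or is isomorphic to $PSL_2(13)$.
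\end{corollary}

Jordan's theorem for compact Lie groups gives a second consequence.

\begin{corollary}
There is an absolute constant $J$ such that every finite group acting on any definite $4$-manifold has an abelian subgroup of rank at most two and index at most $J$.
\end{corollary}

Earlier classifications require small $b_2$ or a trivial action on homology. For $b_2=0$, the classification up to index two is due to Mecchia and Zimmermann \cite{mz06,mz11}, and Chen, Kwasik and Schultz \cite{cks} removed the index two ambiguity. For $b_2=1$ it is due to Hambleton and Lee \cite{hl88} and Wilczy\'nski \cite{wil}. Homologically trivial actions were treated by Hambleton and Lee \cite{hl95} and McCooey \cite{mcc}. Pesikoff \cite{pes} recently found obstructions for several families of homologically non-trivial actions on $\#_n\CP^2$. For a general $4$-manifold, Mundet i Riera and S\'aez-Calvo \cite{ms} obtain a nilpotent subgroup whose index is bounded in terms of the manifold.

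We leave three questions open. We do not know whether $A_7$ acts, or whether passing to a subgroup of index two is ever necessary. Also, the manifolds of Theorem \ref{thm:ex} are not simply connected, and we do not know whether $PSL_2(13)$ acts on a simply connected definite $4$-manifold.

To prove Theorem \ref{thm:main} we attach a canonical tree to each elementary abelian subgroup with a fixed point. The normaliser acts on this tree, and we construct a linear representation from a fixed vertex. The product relation behind the tree, and the partial order that it defines, are taken from \cite[\S 5]{bar1}. We need this relation also for involutions that reverse unit vectors, which are excluded in \cite{bar1}. For these we run Donaldson's cobordism over a surface. A families version of the cobordism appears as motivation in \cite{bar2}, and the difficulty with reducibles noted there does not arise over a base of dimension two. We use the classification of finite simple groups. Theorem \ref{thm:ex} is obtained by thickening the acyclic $2$-complexes of Oliver and Segev \cite{os}.

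\subsection{Structure of the paper}
Section \ref{sec:loc} sets up localisation, Section \ref{sec:prod} proves the product relation and Section \ref{sec:tree} constructs the tree. Section \ref{sec:surf} studies non-orientable fixed surfaces. We prove Theorem \ref{thm:main} in Section \ref{sec:ab} for groups with a non-trivial abelian normal subgroup, and in Section \ref{sec:simple} for all others. The examples are in Section \ref{sec:ex}.

\section{Localisation}\label{sec:loc}

Let $X$ be a definite $4$-manifold. By Donaldson's theorem \cite{don87}, $H^2(X;\Z)$ has an orthonormal basis $\{e_a\}_{a\in\Omega}$, unique up to signs. We call the elements of $\Omega$ \emph{nodes}. A group acting on $X$ permutes the nodes, and an element fixing the node $a$ sends $e_a$ to $\pm e_a$. Let $L_a$ be the line bundle with $c_1(L_a)=e_a$.

Let $A\ne1$ be an elementary abelian $p$-group acting on $X$. Cohomology has coefficients in $\F_p$ unless stated otherwise. By the localisation theorem \cite[III.3]{td}, $A$ has a fixed point if and only if $H^*(A)\to H^*_A(X)$ is injective. If $e_a$ lifts to $w\in H^2_A(X)$, then $\int_Xw^2=1$, which implies injectivity. In particular,
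\begin{equation}\label{equ:lift}
\text{if the action of $A$ lifts to $L_a$, then } X^A\ne\emptyset.
\end{equation}

The next lemma is a variant of Borel's formula for spheres. We will apply it to $X$ and to surfaces.

\begin{lemma}\label{lem:smith}
Let $A$ be an elementary abelian $2$-group acting smoothly on a closed connected manifold $M$ of dimension $2n$. Suppose that $H^*(M)$ lies in degrees $0,n,2n$, and that $A$ permutes an orthonormal basis of $H^n(M)$.
\begin{itemize}
\item[(1)] If $A$ fixes a basis element, then $M^A\ne\emptyset$.
\item[(2)] If $M^A=\emptyset$, then the kernel of $H^*(A)\to H^*_A(M)$ is generated by a product of $2n+1$ non-zero linear forms on $A$. The kernel of each form has a fixed point.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Borel spectral sequence. Let $e$ be an invariant basis element and put $\eta=d_{n+1}e$. Then $0=d_{n+1}(e^3)=\eta e^2$, so $\eta=0$. Thus $e$ lifts to a class $w$ with $\int w^2=1$. This proves (1).

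In general the middle row is $\bigoplus H^*(A_e)$, summed over the orbits of basis elements $e$ with stabilisers $A_e$. It consists of transfers of classes that lift, so it consists of permanent cycles. The top class equals $e^2$, so it survives on restriction to each $A_e$. By Shapiro's lemma $d_{n+1}$ therefore vanishes on it, and it transgresses to a class $\theta\in H^{2n+1}(A)$ generating the kernel. If $M^A=\emptyset$, the localisation theorem puts a product of non-zero linear forms in this kernel. Hence $\theta$ is itself such a product. If $B$ is the kernel of one of its factors, then $\theta|_B=0$. So $H^*(B)\to H^*_B(M)$ is injective, and $M^B\ne\emptyset$.
\end{proof}

The normaliser of $A$ permutes the forms in (2), with their multiplicities. If it acts irreducibly on $A$, and $A$ has rank $r\ge2$, then each orbit of forms spans the dual of $A$ and has sum zero. Thus
\begin{equation}\label{equ:orbit}
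\text{each orbit of forms has at least $r+1$ elements.}
\end{equation}

A group of prime order $p$ acting on $X$ always has a fixed point. If it fixes no node, a generator has Lefschetz number $2$. Otherwise use Lemma \ref{lem:smith}(1) for $p=2$, and \eqref{equ:lift} with $H^3(\Z_p;\Z)=0$ for odd $p$.

Now suppose that $X^A\ne\emptyset$, and put $t=|\Omega^A|$. For odd $p$ the components of $X^A$ are points and $2$-spheres \cite[Proposition 2.4]{ed}. For $a\in\Omega^A$ let $\sigma_a$ be the sign character by which $A$ acts on $e_a$. As there is a fixed point, $e_a$ lifts to $H^2_A(X;\Z_{\sigma_a})$. Let $w_a\in H^2_A(X)$ be the reduction of such a lift. Any two choices differ by a constant, that is, by an element of $H^2(A)$.

Let $P=H^*(A)$ if $p=2$, and let $P\subset H^*(A)$ be the polynomial ring generated by first Chern classes if $p$ is odd. Let $\K$ be the fraction field of $P$ and put
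\[
R=H^*(X^A)\otimes\K,\qquad \langle u\rangle=\sum_F\int_F\frac{u}{\mathrm{eu}(N_F)},
\]
where $F$ runs over the components of $X^A$, and $\mathrm{eu}(N_F)$ is the equivariant Euler class of the normal bundle. The algebra $R$ is a product of local algebras, one for each $F$. We write $u(F)\in\K$ for the value of $u$ at a point of $F$. The form $\langle uv\rangle$ is non-degenerate, and $\langle\ \rangle$ extends integration over $X$. Regarding $w_a$ as an element of $R$, we have
\[
\langle1\rangle=\langle w_a\rangle=0,\qquad \langle w_aw_b\rangle=\delta_{ab}.
\]
The non-trivial orbits in $\Omega$ contribute only $P$-torsion to the Borel spectral sequence, so $\dim R\le t+2$. It follows that $\dim R=t+2$, and that $1^\perp$ has a basis consisting of $1$ and the $w_a$.

\section{Product relations}\label{sec:prod}

For odd primes our input is the following theorem.

\begin{theorem}[{\cite[Theorem 1.1]{bar1}}]\label{thm:bar}
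Let $\Z_p$ act on $X$ and fix a node, where $p$ is an odd prime. There is an equivariant connected sum $X'$ of linear actions on $\CP^2$, an equivariant isometry $H^2(X';\Z)\cong H^2(X;\Z)$, and a bijection between the components of the fixed sets. These preserve the normal weights, the classes of the fixed spheres and the weights of equivariant line bundles.
\end{theorem}

For involutions we use instantons.

\begin{proposition}\label{prop:triple}
Let $A=\langle c\rangle$ have order two and let $a,b,f\in\Omega^A$ be distinct. Then $\int_Xw_aw_bw_f=0$ in $H^2(A)$.
\end{proposition}

\begin{proof}
Put $S=\mathbb{RP}^2$ and $\mathcal X=(X\times S^2)/A\to S$. Since $H^2(A)\cong H^2(S)$, we must show that $\int_{\mathcal X}w_aw_bw_f=0$. This number does not change if a class from $S$ is added to one of the factors.

Reverse the orientation of $X$ and choose metrics $g_z$, $z\in S^2$, with $g_{-z}=c^*g_z$. We carry out Donaldson's construction \cite{don83,don87} for this family, using the $SU(2)$-bundle $E$ with $c_2=1$. As the antipodal map is free, compatibility with $c$ does not obstruct transversality. The two parameters affect the construction in two places.

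The first concerns non-trivial flat connections. These are irreducible, form a compact set and have index $-3$. Since $-3+2<0$, a small holonomy perturbation depending on $z$ leaves the product connection as the only solution on the trivial bundle. We use the perturbations of \cite[\S3]{kr}, for which an Uhlenbeck limit of solutions solves the same perturbed equation. We multiply by a cut-off function of averaged holonomy traces, so that the perturbation vanishes on an Uhlenbeck neighbourhood of the ideal connections lying over the product connection. The only end of the moduli space is then the usual collar.

The second concerns reducibles. For each $z$ there is one for each node $n$, on $L_n\oplus L_n^{-1}$. The linearisation normal to it is complex linear of index $3$, and such an operator fails to be surjective in real codimension $8$. So a small local perturbation makes every reducible regular.

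Now perturb the remaining compact part to be regular, truncate, and divide by $A$. We obtain a compact $7$-manifold $\mathcal W\to S$. Its boundary consists of a copy of $\mathcal X$ and of $\CP^2$-bundles over closed surfaces, one for each orbit in $\Omega$.

Let $x_0\in X^A$. The centre $\pm1$ of the gauge group acts trivially on the real rank four bundle $\mathrm{Hom}_{\mathbb H}(E_{x_0},E)$, which therefore descends to a bundle $V$ on $\mathcal W\times_S\mathcal X$. Put
\[
\mu_a=\int_X\mathrm{eu}(V)\,w_a\in H^2(\mathcal W;\F_2).
\]
Rationally, and up to sign, $\mathrm{eu}(V)$ is $\frac14p_1$ of the universal adjoint bundle minus a class pulled back from $\mathcal W$. So on the fibres of the boundary, $\mu_a$ is the reduction of Donaldson's $\mu$-class. It restricts to $e_a$ on $X$, and to zero on the link of each reducible $n\ne a$ \cite[Chapter 5]{dk}.

Thus $\mu_a|_{\mathcal X}$ differs from $w_a$ by a class from $S$. On each $\CP^2$-bundle at least two of $\mu_a,\mu_b,\mu_f$ are pulled back from the base surface, so the triple product vanishes there. The result follows from $\int_{\partial\mathcal W}\mu_a\mu_b\mu_f=0$.
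\end{proof}

\begin{proposition}\label{prop:rel}
Let $A$ be elementary abelian with $X^A\neq\emptyset$. For distinct $a,b\in\Omega^A$ put $s_{ab}=\langle w_aw_b^2\rangle$. Then in $R$ we have
\begin{equation}\label{equ:rel}
(w_a-s_{ab})(w_b-s_{ba})=0.
\end{equation}
\end{proposition}

\begin{proof}
Let $A$ have odd prime order. By Theorem \ref{thm:bar} we may compute in $X'$. There an invariant $3$-sphere separates the summands $a$ and $b$, with $w_a$ constant on one side and $w_b$ constant on the other. This gives a relation of the form \eqref{equ:rel}, and pairing with $w_a$ and $w_b$ identifies the constants.

If $p$ is odd and $A$ is not cyclic, then $X^A$ is finite. At a fixed point the left side of \eqref{equ:rel} is a quadratic form on $A$. It vanishes on each subgroup of order $p$, so it is zero.

Let $p=2$. For $f\ne a,b$ the quadratic form $\langle w_aw_bw_f\rangle$ vanishes on every involution by Proposition \ref{prop:triple}, so it is zero. Also $w_aw_b\in1^\perp$. Hence $u=w_a-s_{ab}$ and $v=w_b-s_{ba}$ satisfy $uv=\kappa$ for a constant $\kappa$. We have $Sq^1w_a=\sigma_aw_a$, so $Sq^1u=\sigma_au+\alpha$ and $Sq^1v=\sigma_bv+\beta$ for constants $\alpha,\beta$. Then
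\[
Sq^1\kappa=(\sigma_a+\sigma_b)\kappa+\alpha v+\beta u.
\]
Since $1,u,v$ are independent, $\alpha=\beta=0$. Now $Sq^2\kappa=\kappa(u+v)+\sigma_a\sigma_b\kappa$, which forces $\kappa=0$.
\end{proof}

\section{The tree of an elementary abelian group}\label{sec:tree}

In this section $A\neq1$ is elementary abelian and $X^A\ne\emptyset$. A \emph{component} means a component of $X^A$. The \emph{values} of a node $a\in\Omega^A$ are the elements $w_a(F)$. The \emph{branches} at a vertex of a tree are the connected pieces of its complement.

\begin{theorem}\label{thm:tree}
There is a tree $T_A$ with vertex set $\Omega^A\sqcup\pi_0(X^A)$, on which the normaliser of $A$ acts, with the following properties.
\begin{itemize}
\item[(1)] The minimal polynomial of $w_a$ is cubic, and its roots are the values of $a$. The branches at $a$ correspond bijectively to the values. A component $F$ lies in the branch $w_a(F)$, and a node $b$ lies in the branch $s_{ab}$.
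\item[(2)] The neighbour of $a$ in a branch is a component of positive dimension if and only if the corresponding root is repeated.
\item[(3)] Every other edge has ends that are nodes or isolated points; we call it a \emph{neck}. Isolated points are leaves. If $S\subset X^A$ is the part lying on one side of a neck, then $\langle1_S\rangle\ne0$.
\end{itemize}
\end{theorem}

\begin{proof}
If $t=0$, then $X^A$ is connected or consists of two points, which we join by a neck. Assume $t>0$.

The Gram matrix of $1,w_a,w_a^2$ is non-singular. By \eqref{equ:rel}, every polynomial in $w_a$ is orthogonal to the $t-1$ independent elements $w_b-s_{ba}$. So the minimal polynomial of $w_a$ is cubic. Each $s_{ab}$ is a root, because $w_a-s_{ab}$ is a zero divisor.

Put $f_a(F)=w_a(F)$ and $f_a(b)=s_{ab}$. For distinct nodes $a,b$ and any third vertex $v$ we claim that
\begin{equation}\label{equ:nest}
f_a(v)=f_a(b)\quad\text{or}\quad f_b(v)=f_b(a).
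\end{equation}
If $v$ is a component, evaluate \eqref{equ:rel} on it. If $v$ is a node, multiply \eqref{equ:rel} by the non-zero element $(w_v-s_{va})(w_v-s_{vb})$, on which $w_a$ and $w_b$ act as the scalars $s_{av}$ and $s_{bv}$.

Fix a component $F_0$, and write $a<v$ if $a$ is a node and $f_a(v)\neq f_a(F_0)$. By \eqref{equ:nest}, $a<b$ implies $f_b(a)=f_b(F_0)$, and $a<b<v$ implies $f_a(v)=f_a(b)$. Moreover, two nodes below the same vertex are comparable. So $<$ is a partial order in which the predecessors of each vertex form a chain.

A \emph{cell} is a maximal set of vertices no two of which are separated by a function $f_a$. This notion does not involve $F_0$. In terms of $<$, one cell is the set of minimal vertices. Each other cell consists of a node $a$ together with its immediate successors of a given value $f_a$. Thus each cell has at least two members. Joining the cells to their members gives a tree, in which the branches at $a$ are the level sets of $f_a$.

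Fix a cell $\gamma$, and add a constant to each $w_b$ so that the branch at $b$ containing $\gamma$ has value $0$. For a node $a\in\gamma$ put $\epsilon_a=w_a^2-\langle w_a^3\rangle w_a$. For a component $F\in\gamma$ let $\epsilon_F$ be the top degree class on $F$ with $\langle\epsilon_F\rangle=1$. By \eqref{equ:rel}, the elements $\epsilon_v$, $v\in\gamma$, annihilate one another and are orthogonal to all the $w_b$. They satisfy $\langle\epsilon_v\rangle=1$. The orthogonal complement of the $w_b$ is two-dimensional and contains $1$, so any two $\epsilon_v$ differ by a constant.

Suppose that two of them are different. Then they are non-zero multiples of complementary idempotents. A third would annihilate their difference, so $\gamma$ has exactly two members. A member that is a component must be a point. In this case we replace $\gamma$ by an edge, which is a neck.

Otherwise they all equal one element $\epsilon$, with $\epsilon^2=0$. On a component outside $\gamma$, some $w_a$ with $a\in\gamma$ is invertible, and $w_a\epsilon=0$. So $\epsilon$ vanishes there. Hence $\gamma$ contains a component $F$. It is unique and of positive dimension, since $\epsilon_F=\epsilon$. In this case we identify the vertex $\gamma$ with $F$.

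This defines $T_A$. If the roots for $a\in\gamma$ are $0,u,v$, then $\langle w_a^3\rangle=u+v$. So $\epsilon_a$ has value $-uv$ on the branches $u$ and $v$, and value $0$ on the branch containing $\gamma$. Statements (2) and (3) follow. An element normalising $A$ sends each $w_a$ to some $\pm w_{a'}$ plus a constant, so it preserves the construction.
\end{proof}

We call a node with three values \emph{trivalent}. By (2), a group normalising $A$ and fixing a node that is not trivalent preserves a component.

\begin{lemma}\label{lem:values}
Let $a\in\Omega^A$.
\begin{itemize}
\item[(1)] If $C\subset A$ has order $p$ and fixes $e_a$, then the values of $a$ do not all have the same restriction to $C$.
\item[(2)] Suppose that $A$ fixes $e_a$ and is not cyclic. Then $A$ has rank two, and up to a constant the values of $a$ are $0,u,v$ for a basis $u,v$ of the character group. A group normalising $A$ and fixing $a$ and a branch at $a$ acts reducibly on $A$.
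\end{itemize}
\end{lemma}

\begin{proof}
The coefficients of the minimal polynomial of $w_a$ are polynomials in the integrals $\langle w_a^j\rangle$. So it restricts to the minimal polynomial for $C$. For $C$, the class $w_a$ is the first Chern class of an equivariant line bundle. On each component it is therefore a constant plus a class of square zero. A single value would give a minimal polynomial of degree at most two. This proves (1).

In (2) the values are Chern classes of characters, and by (1) their differences span the character group. An element preserving the branch $0$ sends $\{u,v\}$ to $\pm\{u,v\}$, so it preserves the line spanned by $u+v$.
\end{proof}

\begin{lemma}\label{lem:basis}
Let $A=\langle c\rangle$ have order two. No node is trivalent. Let $F$ be a fixed surface, and let $B$ be the set of nodes adjacent to $F$ that have only one value. Then $ce_b=-e_b$ for $b\in B$, and $H^1(F)$ has a canonical orthonormal basis $\{\alpha_b\}_{b\in B}$. In particular $F$ is a sphere or is non-orientable.
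\end{lemma}

\begin{proof}
Write $H^*(A)=\F_2[x]$. Values differ by $0$ or $x^2$, so a node has at most two. By the proof of Theorem \ref{thm:tree}, if $a$ has two values then the nilpotent part of $w_a$ is a multiple of a top degree class. If $b$ has the single value $0$, then $w_b$ is supported on the adjacent surface, and $ce_b=-e_b$ by Lemma \ref{lem:values}(1).

For $b\in B$ write $w_b=x\alpha_b+\nu_b$ with $\alpha_b\in H^1(F)$ and $\nu_b\in H^2(F)$. Then $\int_F\alpha_b\alpha_{b'}=\langle w_bw_{b'}\rangle=\delta_{bb'}$. Each class in $H^1(F)$ can be put into $1^\perp$ by adding a multiple of $\epsilon_F$. As $1$ and the $w_a$ span $1^\perp$, the $\alpha_b$ span $H^1(F)$.
\end{proof}

Thus every component is a point, a circle, a sphere or a non-orientable surface. The last occurs only if $|A|=2$.

\begin{lemma}\label{lem:comp}
If $G$ normalises $A$ and preserves a component $F$ which is a point, a circle or a sphere, then $G$ embeds in $SO(5)$.
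\end{lemma}

\begin{proof}
The group acts faithfully on the normal bundle of $F$. For a point, $G\subset SO(4)$.

For a circle, $A\cong\Z_2^2$. The holonomy of an invariant connection on the normal bundle commutes with $A$, so it has order at most two. If it is trivial, then $G\subset S(O(2)\times O(3))$. Otherwise the bundle is the sum of a trivial line bundle and $(S^1\times\mathbb R^2)/\pm1$. The action on the second summand is faithful, so $G\subset(O(2)\times O(2))/\pm1$. This embeds in $SO(4)$ by the tensor product.

For a sphere, choose an invariant round metric and an invariant normal connection of constant curvature. Let $\mathcal G_e$ be the group of orientation preserving symmetries of these data, where $e\ge0$ is the absolute value of the Euler number. Then $\mathcal G_0\cong SO(3)\times O(2)\subset SO(5)$ and
\[
\mathcal G_1=(SU(2)\times N)/\pm1\subset SO(4),
\]
where $N$ is the normaliser of $U(1)$ in $SU(2)$. For $e>0$ we have $\mathcal G_e=\mathcal G_1/\Z_e$. This is isomorphic to $\mathcal G_1$ for odd $e$ and to $\mathcal G_0$ for even $e$.
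\end{proof}

\begin{lemma}\label{lem:odd}
Let $C$ have odd prime order, and let $H$ normalise $C$ and fix a vertex of $T_C$. Then either $H$ preserves a component of $X^C$, or $H$ permutes the three branches at some node transitively. In the second case this node is the only fixed vertex.
\end{lemma}

\begin{proof}
Suppose that neither holds. The fixed subtree then consists of at least two nodes, all trivalent. Let $b$ be a leaf of it, with neighbour $a$. Normalise the values of $b$ to be $0,u,v$, with $a$ in the branch $0$. Some element of $H$ exchanges $u$ and $v$, and it acts on values by a scalar. So $v=-u$.

In the manifold $X'$ of Theorem \ref{thm:bar}, the summand $b$ has three isolated fixed points. The summand attached at the point of value $0$ must be $a$, since any other would separate $a$ from $b$ in $T_C$. At this point $b$ has tangent weights $(u,-u)$, so $a$ has tangent weights $(u,u)$. Then $a$ has only two values, a contradiction.
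\end{proof}

\begin{lemma}\label{lem:order}
Let $p$ be odd and let $g$ normalise $A$. The automorphism of $A$ induced by $g$ has order $1,2,3,4$ or $6$. It has order at most two if $g$ preserves a component or fixes an edge of $T_A$ pointwise.
\end{lemma}

\begin{proof}
If $g$ preserves a sphere, it acts on the normal weight by $\pm1$. If it fixes an isolated point with weights $(u,v)$, it sends them to $\pm(u,v)$ or $\pm(v,u)$. If it fixes a trivalent node, then for one choice of sign $\pm g$ is the linear part of an affine permutation of the three values. Their differences span the character group. So the order divides $6$, and it divides $2$ if a branch is preserved. If $g$ fixes no vertex, then $g^2$ fixes an edge pointwise.
\end{proof}

\section{Non-orientable fixed surfaces}\label{sec:surf}

Let $c$ be an involution and let $F$ be a non-orientable component of $X^c$. Let $H$ be a finite group acting on $X$ that contains $c$ in its centre and preserves $F$. Put $K=H/\langle c\rangle$. The normal bundle of $F$ is non-orientable, so only $1$ and $c$ fix $F$ pointwise. Thus $K$ acts effectively on $F$, permuting the basis $\{\alpha_b\}_{b\in B}$ of Lemma \ref{lem:basis}. We identify subgroups of odd order in $K$ with their lifts to $H$. The \emph{poles} of a subgroup of odd prime order are its fixed points in $F\sqcup B$.

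\begin{lemma}\label{lem:surf}
\begin{itemize}
\item[(1)] A subgroup $C$ of odd prime order $q$ has exactly two poles. An element that normalises $C$ and fixes its poles acts on $C$ by $\pm1$.
\item[(2)] $K$ contains no $\Z_q^2$ with $q$ odd, and no $\Z_2^4$. No subgroup of $K$ acts irreducibly on a normal subgroup $\Z_2^3$.
\item[(3)] Every non-abelian simple subgroup of $K$ is isomorphic to $A_5$.
\item[(4)] There is a character $\chi:K\to\{\pm1\}$ equal to $-1$ on every involution that acts freely on $F$.
\item[(5)] An involution $k\in K$ that lifts to an element of order four has at most two fixed points on $F$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We have $H^*(F/C;\F_2)=H^*(F;\F_2)^C$, so $F/C$ has Euler characteristic $2-|B/C|$. The Riemann--Hurwitz formula then gives $|F^C|+|B^C|=2$. An element fixing the poles preserves a component of $X^C$ or fixes two nodes of $T_C$. So Lemma \ref{lem:order} applies.

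(2) Suppose that $C\subset A\cong\Z_q^2$. Then $A$ fixes both poles of $C$. Neither is a point, as $A$ does not embed in $O(2)$. So $A$ fixes two nodes in $B$. By Lemma \ref{lem:odd} it preserves a point or a sphere, and hence $X^A\ne\emptyset$. Let $b$ be one of the two nodes. Since $c$ centralises $A$ and $ce_b=-e_b$, the values of $b$ in $T_A$ are symmetric under a map $w\mapsto s-w$. They are therefore collinear, contrary to Lemma \ref{lem:values}(2).

A group $\Z_2^3$ cannot fix a point of $F$. Lemma \ref{lem:smith}(2) now excludes $\Z_2^4$. It also attaches three forms to each $\Z_2^3$, so \eqref{equ:orbit} gives the last claim.

(3) By (2), the Sylow subgroups of odd order are cyclic. The non-abelian simple groups with this property are $PSL_2(q)$ with $q$ prime, $PSL_2(2^n)$, $Sz(2^n)$ and $J_1$, as one reads off from \cite{asch}. By (1), the order of any automorphism of $\Z_q$ induced in $K$ divides $4$. This excludes $PSL_2(q)$ for primes $q\ge7$. The remaining groups other than $A_5$ contain $\Z_2^n\rtimes\Z_{2^n-1}$ with $n\ge3$, which is excluded by (2).

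(4) Let $\chi$ be the product of the determinant on $H_1(F;\mathbb R)$ and the sign of the permutation of $B$. A free involution fixes no element of $B$, by Lemma \ref{lem:smith}(1). So $|B|=2m$ and its sign is $(-1)^m$. It has trace $1$ on the $(2m-1)$-dimensional space $H_1(F;\mathbb R)$, so its determinant is $(-1)^{m-1}$.

(5) Let $h$ be a lift, so $h^2=c$. As $c$ reverses $e_b$, the element $h$ fixes no $b\in B$. Localisation gives $\dim H^*(F^k)\le2$. Along a fixed circle $h$ would act by reflections on both the tangent and normal planes of $F$, and would have order two. So $F^k$ is finite.
\end{proof}

Write $O(H)$ for the largest normal subgroup of odd order.

\begin{proposition}\label{prop:K}
If $O(H)=1$, then one of the following holds.
\begin{itemize}
\item[(a)] $K$ has a central involution with a fixed point on $F$.
\item[(b)] $K=K_1$, or $K=K_1\times\langle k\rangle$ with $k$ a free involution. The group $K_1$ is trivial or has a unique minimal normal subgroup $M$, which is isomorphic to $\Z_2^2$ or $A_5$.
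\end{itemize}
\end{proposition}

\begin{proof}
Suppose that (a) fails. If $K$ has a central involution $k$, then $k$ is free and $K=K_1\times\langle k\rangle$ with $K_1=\ker\chi$. Otherwise put $K_1=K$. In both cases $K_1$ has no central involution, and $O(K_1)=1$. By Lemma \ref{lem:surf}(2),(3), each minimal normal subgroup of $K_1$ is $\Z_2^2$ or $A_5$. Two of them would generate a group containing $\Z_2^4$.
\end{proof}

\section{Groups with an abelian normal subgroup}\label{sec:ab}

Throughout this section $G$ is a finite group acting on $X$.

\begin{proposition}\label{prop:vertex}
Let $A$ be a normal elementary abelian $p$-subgroup of $G$ with $|A|>2$ and $X^A\ne\emptyset$. If $G$ fixes a vertex of $T_A$, then $G$ is linear.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:comp} we may assume that $G$ preserves no component of $X^A$. So it fixes a trivalent node $a$. The neighbours $v_1,v_2,v_3$ of $a$ are nodes or isolated points.

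{\bf Step 1: a projective representation.} Give $L_a$ the connection with harmonic curvature for an invariant metric. Let $\widetilde G$ be the group of unitary and anti-unitary automorphisms of $L_a$ that preserve the connection and cover an element of $G$. It is an extension of $G$ by $U(1)$. For each neighbour $v$ we define a line $\lambda_v$ on which the stabiliser $\widetilde G_v$ acts unitarily or anti-unitarily, with $U(1)$ acting by scalars.

If $v$ is a point, let $\lambda_v$ be the fibre of $L_a$ there. If $v=b$ is a node, let $\Gamma$ be the extension of $\widetilde G_b$ by $U(1)$ that acts in the same way on $L_b$. The twisted equivariant Euler classes of $L_a$ and $L_b$ give a class
\[
\int_X\widehat e_a\,\widehat e_b^{\,2}\in H^2(B\Gamma;\Z_{\sigma}),
\]
where $\sigma$ is the sign character of $e_a$. Such a class is the Euler class of a unique representation $\Gamma\to O(2)$ with determinant $\sigma$. On the identity component $U(1)^2$ the class is $\int_X(e_a+x)(e_b+y)^2=x$. So the representation descends to $\widetilde G_b$, and we take it as $\lambda_b$.

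Inducing from one neighbour in each orbit, we make $\lambda_{v_1}\oplus\lambda_{v_2}\oplus\lambda_{v_3}$ a representation of $\widetilde G$. This gives a homomorphism $G\to PU(3)\rtimes\Z_2$. Let $N$ be its kernel. We may assume that $N\ne1$.

{\bf Step 2: the kernel.} The group $N$ fixes $e_a$ and each $v_i$, and it has a lift to $L_a$ acting trivially on each $\lambda_{v_i}$. Let $B\neq1$ be an elementary abelian subgroup of $N$. It has a fixed point by \eqref{equ:lift}. By Theorem \ref{thm:tree}(1), the value of the branch at $a$ in $T_B$ containing $v_i$ is the reduction of $c_1(\lambda_{v_i}|_B)=0$. So all three $v_i$ lie in one branch, and
\begin{equation}\label{equ:branch}
\text{the normaliser of $B$ in $G$ fixes $a$ and a branch at $a$ in $T_B$.}
\end{equation}
By Lemma \ref{lem:values}(2), $N$ contains no subgroup $A_4$.

The three values of $a$ in $T_A$ agree on $A\cap N$, so $A\cap N=1$ by Lemma \ref{lem:values}(1). Hence $N$ centralises $A$. Suppose that $p=2$ and that $z\in N$ is an involution. Then $A'=A\times\langle z\rangle$ has a fixed point, by Lemma \ref{lem:smith}(1). The $v_i$ lie in distinct branches at $a$ in $T_{A'}$, since they do so in $T_A$. So all values of $a$ in $T_{A'}$ agree on $z$, contrary to Lemma \ref{lem:values}(1). Thus $N$ has odd order if $p=2$.

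If $p$ is odd, take $C\subset A$ of order $p$. Then $N$ fixes two vertices of $T_C$, so $N\subset SO(5)$ by Lemmas \ref{lem:odd} and \ref{lem:comp}. The non-abelian simple subgroups of $SO(5)$ are $A_5$ and $A_6$ (see \cite{mz06}), and both contain $A_4$. So for every $p$, the group $N$ has no non-abelian simple subgroup.

{\bf Step 3.} Let $B\subset N$ be a minimal normal subgroup of $G$. It is abelian by Step 2, and it has prime order by \eqref{equ:branch} and Lemma \ref{lem:values}(2). If this order is odd, then $G\subset SO(5)$ by \eqref{equ:branch} and Lemmas \ref{lem:odd} and \ref{lem:comp}.

Otherwise $B=\langle c\rangle$ has order two and $p$ is odd. As $G$ fixes the node $a$ of $T_B$, it preserves a surface $F\subset X^c$. If $F$ is a sphere we are done, so suppose that it is non-orientable. Then $|A|=p$ by Lemma \ref{lem:surf}(2). By Lemma \ref{lem:odd}, $G$ permutes the branches at $a$ in $T_A$ transitively. So does the subgroup of index at most two that fixes the poles of $A$. But a pole determines a vertex of $T_A$, and this vertex is not $a$ because $ce_a=e_a$. This is a contradiction.
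\end{proof}

\begin{lemma}\label{lem:hess}
Let $A$ be an elementary abelian group of odd order with $X^A=\emptyset$. Then $A\cong\Z_3^2$, and $A$ fixes exactly one node.
\end{lemma}

\begin{proof}
Take $C\subset A$ of prime order. Then $A$ fixes a vertex of $T_C$. It cannot preserve a point or a sphere, so by Lemma \ref{lem:odd} it permutes three branches transitively. Thus $A$ is a $3$-group fixing exactly one node. It is not cyclic, and it is linear by Proposition \ref{prop:vertex}. So it has rank two.
\end{proof}

\begin{proposition}\label{prop:free}
If $G$ has an abelian minimal normal subgroup $A$ with $X^A=\emptyset$, then $G$ is linear.
\end{proposition}

\begin{proof}
The group $A$ is not cyclic. Let $Z$ be its centraliser.

{\bf Case $p=2$.} By \eqref{equ:orbit}, the five forms of Lemma \ref{lem:smith} make up a single orbit of size five, and $A$ has rank at most four. An automorphism of order five forces the rank to be four. The forms identify $A$ with the subspace of even weight in $\F_2^5$, and $G/Z$ with a transitive subgroup of $S_5$.

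The kernel $A_1\cong\Z_2^3$ of one of the forms has a finite non-empty fixed set, so every node of $T_{A_1}$ is trivalent. A subgroup $Z'$ of index at most two in $Z$ fixes a vertex of this tree. At a fixed node $Z'$ permutes the three values by translations. In characteristic two such a translation is trivial, so $Z'$ fixes the neighbours. Hence $Z'$ fixes a point of $X^{A_1}$. Since $\Z_2^3$ is its own centraliser in $SO(4)$, we get $|Z|\le16$. Thus $Z=A$.

If $G/A$ is solvable, it has a normal subgroup $\Z_5$ with no fixed vector in $A$. Otherwise it has a normal subgroup $A_5$ with no fixed vector, and $A$ is free over a Sylow $2$-subgroup of $A_5$. In both cases $H^2(G/A;A)=0$. So $G\subset\Z_2^4\rtimes S_5\subset SO(5)$.

{\bf Case $p$ odd.} By Lemma \ref{lem:hess}, $A\cong\Z_3^2$ fixes a unique node $a$, which is then fixed by $G$. By \eqref{equ:lift}, commutators of lifts to $L_a$ give a non-degenerate pairing on $A$. An element of $Z$ preserves this pairing, so it cannot reverse $e_a$. Hence $Z=A\times Z_0$, where $Z_0$ consists of the elements whose lifts commute with those of $A$.

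Suppose that $z\in Z_0$ has prime order. Then $A$ preserves every branch at $a$ in $T_{\langle z\rangle}$, so it fixes a neighbour of $a$. This neighbour is not a node, by the uniqueness of $a$. It is not a point or a sphere, since $X^A=\emptyset$. It is not a non-orientable surface, by Lemma \ref{lem:surf}(2). Hence $Z_0=1$.

Thus $G/A$ is an irreducible subgroup of $GL_2(\F_3)$. Every such subgroup contains $-1$, so $H^2(G/A;A)=0$ and $G\subset\Z_3^2\rtimes GL_2(\F_3)$. This is the subgroup of $PU(3)\rtimes\Z_2$ generated by the Hessian group and complex conjugation.
\end{proof}

\begin{theorem}\label{thm:ab}
If $G$ has a non-trivial abelian normal subgroup, then $G$ has a linear subgroup of index at most two.
\end{theorem}

\begin{proof}
A finite group acting on a tree has a subgroup of index at most two that fixes a vertex. By Propositions \ref{prop:vertex} and \ref{prop:free} we may therefore assume:
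\begin{itemize}
\item[(i)] no normal elementary abelian subgroup of order greater than two has a fixed point;
\item[(ii)] every abelian minimal normal subgroup has order two, and so $O(G)=1$.
\end{itemize}
Let $c$ be a central involution. If $G$ fixes a vertex of $T_{\langle c\rangle}$, it preserves a component of $X^c$. Otherwise it inverts a neck. If the ends of the neck are points, then a subgroup of index two lies in $SO(4)$. In view of Lemma \ref{lem:comp}, two cases remain.

{\bf Case 1: $G$ preserves a non-orientable surface $F\subset X^c$.} Apply Proposition \ref{prop:K} with $H=G$. In case (a), the preimage of the central involution is cyclic of order four, by (i). By Lemma \ref{lem:surf}(5), a subgroup of index at most two fixes a point.

In case (b) we may assume $K_1\ne1$. We claim that $K$ has a subgroup of index at most two isomorphic to $A_4$, $S_4$ or $A_5$. This suffices. Indeed, for each of these groups $H^2(\,\cdot\,;U(1))$ is generated by the class of the spin cover. So any central extension by $\Z_2$ embeds in $SO(3)\times U(1)$ or in $U(2)$.

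If $M\cong A_5$, then $K_1$ is $A_5$ or $S_5$, and we need only exclude $K=S_5\times\langle k\rangle$. There $k$ fixes no element of $F\sqcup B$, so it exchanges the poles of a subgroup $\Z_5$. If $g\in S_5$ acts on $\Z_5$ with order four, then $g$ or $gk$ fixes the poles. This contradicts Lemma \ref{lem:surf}(1).

If $M\cong\Z_2^2$, then $K$ induces an automorphism of order three on $M$. So the preimage $Q\subset G$ of $M$ is $\Z_2^3$ or $Q_8$. Suppose that $Q\cong\Z_2^3$. By (i) it has no fixed point, so $G$ permutes five non-zero forms on $Q$. The orbits of $G$ on the seven non-zero forms have sizes $3,4$ or $3,3,1$. As $5$ is not a sum of threes and fours, there is an invariant form. Its kernel is a minimal normal subgroup of order four, contrary to (ii).

So $Q\cong Q_8$. An automorphism of $Q_8$ that is trivial modulo the centre is inner. Hence the centraliser of $M$ in $K$ is $M\times M'$, where $M'$ is the image of the centraliser of $Q$ and is normal in $K$. By the uniqueness of $M$, we have $M'\cap K_1=1$. Thus $K_1/M$ is $\Z_3$ or $S_3$, acting faithfully on $M$, and $K_1$ is $A_4$ or $S_4$. This proves the claim.

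{\bf Case 2: $G$ inverts a neck between two nodes $a,a'$.} Let $H$ be the subgroup of index two that fixes them. We show that $H$ is linear. It preserves the surface $F$ adjacent to $a$, which we may assume to be non-orientable. If $H$ has a normal subgroup $D\cong\Z_2^2$, then $X^D\ne\emptyset$ by Lemma \ref{lem:smith}(1), and Proposition \ref{prop:vertex} applies to the node $a$. So assume that it has none. As $O(H)=1$, Proposition \ref{prop:K} applies.

In case (a), Lemma \ref{lem:surf}(5) shows that a subgroup of index at most two in $K$ fixes a point of $F$. That subgroup is cyclic or dihedral. Since $O(K)=1$, the group $H$ is a $2$-group. A $2$-group with no normal $\Z_2^2$ is cyclic, dihedral, semidihedral or generalised quaternion, and so it embeds in $U(2)$.

In case (b) we show that $K_1=1$, so that $|H|\le4$. Suppose not. Let $Q\subset H$ be the preimage of a Sylow $2$-subgroup of $M$. Some $3$-element $s$ normalises $Q$ and acts on it non-trivially, so $Q$ is $\Z_2^3$ or $Q_8$. In the first case $s$ acts irreducibly on $[Q,s]\cong\Z_2^2$. This group fixes $e_a$, and $s$ fixes both $a$ and $a'$, contrary to Lemma \ref{lem:values}(2).

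So $Q\cong Q_8$. The preimage of $M$ is normal in $G$, because $M$ is the only non-central minimal normal subgroup of $K$. By the Frattini argument some $g\in G\setminus H$ normalises $Q$. Write $X^c=S_1\sqcup S_2$ for the two sides of the neck. As $Q$ acts freely outside $X^c$, restriction is an isomorphism $\widehat H^*_Q(X;\Z)\cong\widehat H^*_Q(X^c;\Z)$ in Tate cohomology. We may therefore define
\[
\theta_i=\int_X1_{S_i}\in\widehat H^{-4}(Q;\Z)\cong\Z_8.
\]
Then $\theta_1+\theta_2=\int_X1=0$. The element $g$ exchanges $\theta_1$ and $\theta_2$. It acts trivially on $\widehat H^{-4}(Q;\Z)$, which is generated by the inverse of $c_2$ of the unique irreducible representation of degree two. So $2\theta_1=0$. But the restriction of $\theta_1$ to $\langle c\rangle$ reduces mod $2$ to $\langle1_{S_1}\rangle$, which is non-zero by Theorem \ref{thm:tree}(3). So $\theta_1$ generates $\Z_8$, a contradiction.
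\end{proof}

\section{Simple groups}\label{sec:simple}

The following groups have a non-trivial abelian normal subgroup and no subgroup of index two.
\begin{itemize}
\item[(N1)] $\Z_p^3$ for odd $p$, and non-abelian $p$-groups for $p\ge5$.
\item[(N2)] The affine groups $\Z_2^n\rtimes\Z_{2^n-1}$, $n\ge3$, and $\Z_2^4\rtimes SL_2(4)$; the group $A_4\times A_4$; and the Borel subgroup of $PSU_3(4)$.
\end{itemize}
None of them is linear. For (N1) this is standard. By Clifford's theorem the groups in (N2) have no faithful representation of degree at most five. They do not embed in $PU(3)$, because a $2$-subgroup of $PU(3)$ has $2$-rank at most two and has an abelian subgroup of index at most two. So by Theorem \ref{thm:ab}, none of these groups acts on a definite $4$-manifold.

\begin{proposition}\label{prop:simple}
A non-abelian finite simple group $S$ acting on $X$ is isomorphic to $A_5$, $A_6$, $A_7$, $PSL_2(7)$ or $PSL_2(13)$.
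\end{proposition}

\begin{proof}
We go through the classification, taking subgroup structure from \cite{atlas} and the standard theory of groups of Lie type.

{\bf Odd characteristic $p$.} By (N1), $S$ is $PSL_2(p)$, $PSL_2(p^2)$, $PSL_3(3)$ or $PSU_3(3)$. In $PSL_2(q)$ the Borel subgroup induces an automorphism of order $(q-1)/2$ on a Sylow $p$-subgroup. For $p\ge5$ that subgroup has a fixed point, by Lemma \ref{lem:hess}. So Lemma \ref{lem:order} leaves only $q=5,7,9,13$.

Let $S=PSU_3(3)$. A Sylow $3$-subgroup $U$ is non-abelian with centre $C$ of order three, and its normaliser acts irreducibly on $U/C$. As $U$ does not embed in $SO(5)$, Lemmas \ref{lem:comp} and \ref{lem:odd} show that it permutes three branches of $T_C$ transitively, at its only fixed vertex. The kernel of this permutation action has index three and is invariant under the normaliser. This contradicts irreducibility.

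Let $S=PSL_3(3)$. It is generated by two parabolic subgroups $P_i=E_i\rtimes GL_2(\F_3)$, with $E_i\cong\Z_3^2$, that share a Sylow $3$-subgroup. Each $P_i$ induces an automorphism of order eight on $E_i$, so $X^{E_i}=\emptyset$ by Lemma \ref{lem:order}. By Lemma \ref{lem:hess}, $E_i$ fixes a unique node, which is then fixed by $P_i$. The common Sylow subgroup contains both $E_i$, so the two nodes are the same node $a$. Thus $S$ fixes $e_a$. Its Schur multiplier is trivial, so it lifts to $L_a$. This contradicts \eqref{equ:lift}.

{\bf Characteristic two.} We have $PSL_2(4)\cong A_5$, $PSL_3(2)\cong PSL_2(7)$, $Sp_4(2)'\cong A_6$ and $G_2(2)'\cong PSU_3(3)$. Every other simple group of Lie type in characteristic two contains one of the following:
\begin{itemize}
\item $SL_2(2^n)$ or $Sz(2^n)$ with $n\ge3$, or $SL_4(2)$;
\item $SL_3(4)$, $PSL_3(4)$ or $PSU_3(4)$;
\item $PSU_4(2)\cong PSp_4(3)$, or (for the Tits group) $PSL_2(25)$.
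\end{itemize}
The groups in the first two lines contain a group from (N2). Those in the last line have just been excluded.

{\bf Alternating and sporadic groups.} For $n\ge8$ we have $A_n\supset A_8\cong SL_4(2)$. Each sporadic group of order divisible by $11$ contains a Frobenius group $\Z_{11}\rtimes\Z_5$. The groups $J_3$, $He$, $Ru$ and $Th$ contain the Frobenius groups $\Z_{19}\rtimes\Z_9$, $\Z_{17}\rtimes\Z_8$, $\Z_{29}\rtimes\Z_{14}$ and $\Z_{31}\rtimes\Z_{15}$ respectively. All of these violate Lemma \ref{lem:order}. The remaining group $J_2$ contains $PSU_3(3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:ab} we may assume that $G\ne1$ has no non-trivial abelian normal subgroup. Its socle is then a product of groups from Proposition \ref{prop:simple}. Each of these contains $A_4$, so by (N2) there is only one factor $S$, and $S\subset G\subset\mathrm{Aut}(S)$. The groups $A_5$, $A_6$ and $PSL_2(7)$ are linear. We have $[G:S]\le2$ unless $G=\mathrm{Aut}(A_6)$, and that group contains $S_6\subset SO(5)$ with index two.
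\end{proof}

\section{Exceptional actions}\label{sec:ex}

We use the following complexes from \cite[\S3]{os}; for $PSL_2(13)$ see also \cite[\S\S3,5]{ps}. For $G=PSL_2(13)$ and for $G=A_5$ there is a finite acyclic $2$-dimensional $G$-complex obtained from a $G$-graph $Y$ by attaching one free orbit of $2$-cells. The stabilisers in $Y$ are as follows, where $D_{2m}$ is dihedral of order $2m$.
\[
\begin{array}{c|c|c}
G&\text{vertices}&\text{edges}\\ \hline
PSL_2(13)&\Z_{13}\rtimes\Z_6,\ D_{12},\ D_{14},\ A_4&\Z_6,\ \Z_2,\ \Z_2^2,\ \Z_3\\
A_5&A_4,\ D_6,\ D_{10}&\Z_3,\ \Z_2,\ \Z_2
\end{array}
\]
For $A_5$ this is the $2$-skeleton of the Poincar\'e sphere. We will place a definite manifold at each vertex, join these along the edges, and do surgery along the $2$-cells.

Call a point of a $4$-dimensional action \emph{toric} if its stabiliser $E$ is cyclic or $\Z_2^2$, and its oriented tangent space is a sum $\mathbb C_u\oplus\mathbb C_v$ of two characters. Here $(u,v)$ is a \emph{generating pair} for the character group of $E$. A \emph{blow-up} is an equivariant connected sum with copies of $\CP^2$ along an orbit.

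\begin{lemma}\label{lem:blow}
Suppose that an action has a toric point with stabiliser $E$, and let $1\ne E'\subset E$. After finitely many blow-ups it has arbitrarily many orbits of toric points with stabiliser exactly $E'$, with any prescribed generating pairs as tangent weights.
\end{lemma}

\begin{proof}
At a point with weights $(u,v)$, attach the linear action on $\mathbb P(\mathbb C_0\oplus\mathbb C_u\oplus\mathbb C_{-v})$ along its first coordinate point. The other two coordinate points lie in different orbits and have stabiliser $E$. Their weights are $(u,u+v)$ and $(u+v,v)$. These two moves generate the action of $SL_2(\Z)$ on the finite set of generating pairs, which is transitive. This proves the case $E'=E$. If $E'\ne E$, first reach a pair with $\ker v=E'$. Nearby points on the second axis are then toric with stabiliser $E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
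Each vertex group acts linearly on $\CP^2$. For $A_4$ and the dihedral groups we use $SO(3)\subset PU(3)$. For $\Z_{13}\rtimes\Z_6$ we use $\mathrm{diag}(\zeta,\zeta^3,\zeta^9)$ with $\zeta=e^{2\pi i/13}$, the cyclic permutation of the coordinates, and complex conjugation.

Every edge group is contained in the stabiliser of a toric point of each adjacent vertex action. For $\Z_{13}\rtimes\Z_6$, the point $[1:1:1]$ has stabiliser $\Z_6$. For $A_4$, the rotation axes give points with stabilisers $\Z_2^2$ and $\Z_3$. For $D_{2m}$, the point $[1:i:0]$ has stabiliser $\Z_m$, and the axes of the half-turns in the first two coordinates give stabilisers $\Z_2$ or $\Z_2^2$.

Place a copy $M_y$ of the appropriate action at each vertex $y$ of $Y$, so that $G$ acts on the disjoint union. Choose one edge from each orbit. By Lemma \ref{lem:blow}, after blow-ups we can find a point in each of the two adjacent manifolds whose stabiliser is exactly the edge group, with weights $(u,v)$ and $(u,-v)$ respectively. We can take all these points in different orbits. Form the connected sums at all their translates.

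The result is a connected oriented $G$-manifold $X_0$ with $\pi_1(X_0)=\pi_1(Y)$. Its intersection form is the sum of those of the $M_y$, so it is positive definite.

The singular set of $X_0$ has dimension at most two. By general position, the attaching loop of a $2$-cell is represented by an embedded circle in the free part whose translates are disjoint. Since the $2$-complex is acyclic, these circles form a basis of $H_1(X_0;\Z)$. Frame one of them, transport the framing by $G$, and do surgery on all of them. We obtain a $G$-manifold $X$ with $H_1(X;\Z)=0$. Surgery on a basis of $H_1$ changes neither $H_2$ nor the intersection form, so $X$ is a definite $4$-manifold.

The group $PSL_2(13)$ has no non-trivial projective representation of degree less than six, so it is not linear. This proves (1).

For $G=A_5$, the manifold $X$ has a node with stabiliser $A_4$. In a standard example $A_5$ fixes a vertex of the tree of summands. The stabiliser of any other summand fixes the point at which that summand is attached towards this vertex. A summand $\CP^2$ with stabiliser $A_4$ would thus give an embedding $A_4\subset U(2)$, which does not exist. This proves (2).
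\end{proof}

Corollary \ref{cor:iff} follows from Theorems \ref{thm:main} and \ref{thm:ex}(1). The fundamental group of $X$ above is that of the acyclic complex. It is the binary icosahedral group for $A_5$, and it is non-trivial for $PSL_2(13)$ by \cite[Theorem C]{ps}.

\end{document}
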